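\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
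\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Uniqueness of non-K\"ahler Calabi-Yau metrics]{Uniqueness of non-K\"ahler Calabi-Yau metrics\\ in an Aeppli class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Ricci-flat K\"ahler metric on a compact manifold is determined by its cohomology class. We prove the analogue for pluriclosed metrics with vanishing Bismut Ricci form on any compact complex manifold: two such metrics in the same Aeppli class differ by an automorphism. This extends to all dimensions the uniqueness theorem of Garcia-Fernandez, Rubio, Shahbazi and Tipler for the twisted Calabi-Yau equation on surfaces. The existence half of their theorem is shown to fail in every dimension $n\geq 3$. For the twisted Hull-Strominger system, we prove uniqueness in an Aeppli class when the pairing on the structure group is positive definite, and give a counterexample when it is indefinite. The main tool is a variational problem for holomorphic annuli.
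\end{abstract}

\maketitle

\section{Introduction}

The theorem of Calabi and Yau \cite{Yau} has two halves: on a compact K\"ahler manifold with $c_1=0$, a K\"ahler class contains at most one Ricci-flat K\"ahler metric, and it contains at least one. Both are statements about a scalar equation for a K\"ahler potential. A pluriclosed metric, that is, a hermitian form $\omega$ with $dd^c\omega=0$, also has a class, which lies in the Aeppli cohomology $H^{1,1}_A(X,\RR)$. Its potential, however, is a one-form. The equations become a system, and Calabi's uniqueness argument no longer applies.

Garcia-Fernandez, Rubio, Shahbazi and Tipler \cite{GRST} proposed that Aeppli classes should nevertheless parametrize canonical metrics. They studied the \emph{twisted Calabi-Yau equation}
\begin{equation}\label{eq:tCY}
d\Psi=\theta_\omega\wedge\Psi,\qquad d\theta_\omega=0,\qquad dd^c\omega=0,
\end{equation}
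for a hermitian form $\omega$ with Lee form $\theta_\omega$ and an $(n,0)$-form $\Psi$ of unit norm on a compact complex $n$-fold $X$. Using the classification in \cite{GI}, they proved that a surface carrying one solution carries exactly one in each positive Aeppli class \cite[Thm.~2.15]{GRST}. They asked whether this persists in higher dimensions, and for the twisted Hull-Strominger system on a holomorphic Courant algebroid \cite[Questions 2.14 and 4.3]{GRST}.

Solutions of \eqref{eq:tCY} are examples of \emph{Bismut Hermitian-Einstein} (BHE) metrics, the pluriclosed metrics with vanishing Bismut Ricci form. These are the fixed points of pluriclosed flow \cite{ST1,ST2}. They are well understood when $X$ has a model metric. On manifolds with a Bismut-flat metric the flow converges to a Bismut-flat metric, by work of Garcia-Fernandez, Jordan and Streets \cite{GJS}, extended by Lauret \cite{Lau} and completed by Barbaro and Pediconi \cite{BP}. On K\"ahler manifolds with $c_1=0$ it converges to a Calabi-Yau metric, by Streets \cite{St2}.

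There are now many BHE manifolds of neither kind \cite{ALL,PR}, and for them the results we know of are local or conditional. Lee proved linear and dynamical stability \cite{Lee1,Lee2}. On quasi-regular threefolds, Apostolov, Lahdili and Lee found a Mabuchi functional which is convex along smooth geodesics of positive scalar curvature \cite{ALL}. The present paper proves global uniqueness with no assumption on $X$.

\subsection{Summary of results}

Throughout, manifolds are connected and $\Aut_0X$ is the identity component of the group of biholomorphisms of $X$. Our main result is the following.

\begin{introthm}{\ref{th:main}}
Let $\omega_0,\omega_1$ be BHE metrics on a compact complex manifold $X$, with $[\omega_0]=[\omega_1]\in H^{1,1}_A(X,\RR)$. Then $\omega_0=\varphi^*\omega_1$ for some $\varphi\in\Aut_0X$.
\end{introthm}

In particular, in any dimension an Aeppli class contains at most one solution of \eqref{eq:tCY}, up to $\Aut_0X$ and a constant phase in $\Psi$ (Corollary \ref{cor:tCY}). The automorphisms are needed already on Hopf surfaces (Remark \ref{rem:aut}). Uniqueness also provides an obstruction to existence, and shows that the other half of \cite[Thm.~2.15]{GRST} is special to surfaces.

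\begin{introthm}{\ref{th:nonexistence}}
For every $n\geq3$ there is a compact complex $n$-fold with a solution $(\Psi,\omega_0)$ of \eqref{eq:tCY}, and with positive Aeppli classes arbitrarily close to $[\omega_0]$ which contain no solution. These classes determine the same holomorphic Courant algebroid as $\omega_0$.
\end{introthm}

Next, let $P$ be a holomorphic principal bundle over $X$ with connected reductive structure group $G$. Fix a maximal compact subgroup $K$, with Lie algebra $\fk$, and a non-degenerate invariant symmetric pairing $c$ on $\fk$, extended $\CC$-bilinearly. The \emph{twisted Hull-Strominger system}, for $(\Psi,\omega)$ as above and a reduction $h$ of $P$ to $K$, is
\begin{equation}\label{eq:tHS}
F_h\wedge\omega^{n-1}=0,\quad d\Psi=\theta_\omega\wedge\Psi,\quad d\theta_\omega=0,\quad dd^c\omega=c(F_h\wedge F_h).
\end{equation}
When $\theta_\omega$ is exact this is the Hull-Strominger system. A solution determines a holomorphic Courant algebroid and an Aeppli class on it (see \eqref{eq:sameclass}). Here uniqueness depends on the signature of $c$.

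\begin{introthm}{\ref{th:positive}}
If $c$ is positive definite on $\fk$, two solutions of \eqref{eq:tHS} on $(X,P)$ with the same Aeppli class are related by a holomorphic automorphism of $P$ covering an element of $\Aut_0X$, up to a constant phase in $\Psi$.
\end{introthm}

\begin{introthm}{\ref{th:indefinite}}
For every $n\geq2$ there are a compact K\"ahler $n$-fold $X$ with trivial canonical bundle, an $\SL(2,\CC)\times\SL(2,\CC)$-bundle $P$ and an indefinite pairing $c$, with two solutions of the Hull-Strominger system which have the same Aeppli class and whose hermitian forms are not related by any automorphism of $X$.
\end{introthm}

The possibility of several solutions in one Aeppli class was also raised by Wu \cite{Wu}. Our examples do not have the sign of $c$ used in physics when one factor of $P$ is the holomorphic frame bundle of $X$, and we leave that case open (Remark \ref{rem:sign}).

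To prove Theorem \ref{th:main}, we compare $\omega_0$ and $\omega_1$ along holomorphic annuli in $X$, attaching one metric to each boundary circle. An action functional on annuli takes negative values whenever $\omega_0\neq\omega_1$, and a penalized version of it has Lipschitz minimizers. Since the metrics are pluriclosed, the complex Hessian of the action is a boundary term, expressed by the two Bismut connections. An index count then gives an inequality between the holonomies of these connections on $K_X^{-1}$. This inequality replaces the maximum principle for K\"ahler potentials.

The model for this argument is the two-point maximum principle for maximal spacelike graphs (cf.~\cite{Li}). The index count is in the spirit of Micallef and Moore \cite{MM}, and the use of automorphisms to remove a cokernel goes back to Bando and Mabuchi \cite{BM}. Minimization over holomorphic discs of finite area has recently been applied to other problems, see e.g.~\cite{LSWZ,QT}. The Bochner formula in Section \ref{sec:linear} is due to Streets \cite{St1,St2}.

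\section{Linear theory}\label{sec:linear}

\subsection{The Bismut connection}

We write $d^c=i(\dbar-\partial)$, $\omega=ig_{j\bar l}\,dz^j\wedge d\bar z^l$, $g=\omega(\cdot,J\cdot)$ and $H=-d^c\omega=d\omega(J\cdot,J\cdot,J\cdot)$. Two pluriclosed metrics have the same Aeppli class when their difference is $(d\xi)^{1,1}$ for a real one-form $\xi$.

Set $\nabla^\pm=\nabla^g\pm\frac12g^{-1}H$. A Killing field $W$ is $\nabla^\pm$-parallel if and only if $dW^\flat=\pm i_WH$. The Bismut connection $\nabla^+$ is hermitian, and on $T^{1,0}X$ it is given by
\begin{equation}\label{eq:Bismut}
g_{m\bar l}(\nabla^+w)^m=g_{m\bar l}\,dw^m+\partial_mg_{j\bar l}\,w^mdz^j+(\partial_{\bar j}g_{m\bar l}-\partial_{\bar l}g_{m\bar j})\,w^md\bar z^j .
\end{equation}

\begin{definition}
A pluriclosed metric is \emph{BHE} if the connection induced by $\nabla^+$ on $K_X^{-1}$ is flat.
\end{definition}

The two equations involving $\theta_\omega$ in \eqref{eq:tCY} and \eqref{eq:tHS} imply $\nabla^+\Psi=0$ \cite[Lem.~2.2]{GRST}. Hence solutions of \eqref{eq:tCY} are BHE.

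Fix a flat connection $D$ on $K_X^{-1}$. For any hermitian form $\omega$, define a real one-form
\[
b(\omega)=\Im(\nabla^+-D),
\]
where $\nabla^+$ acts on $K_X^{-1}$. It is closed when $\omega$ is BHE. Taking the trace in \eqref{eq:Bismut}, we find that, up to a term depending only on $D$ and the coordinates,
\begin{equation}\label{eq:b}
i\,b(\omega)^{1,0}=g^{p\bar q}\partial_pg_{j\bar q}\,dz^j-\tfrac12\partial\log\det g .
\end{equation}

\subsection{Fredholm alternative}

In the rest of this section $\omega$ is a BHE metric on a compact manifold $X$, and $D$ is induced by its Bismut connection, so that $b(\omega)=0$. Let $\nabla$ be the Chern connection, with torsion $T_{pj\bar m}=\partial_pg_{j\bar m}-\partial_jg_{p\bar m}$. To a real one-form $v$ we associate $a=iv^{1,0}$, and we define a real operator $\cL\colon\Omega^1\to\Omega^1$ by $i(\cL v)^{1,0}=Ea$, where
\[
(Ea)_j=g^{p\bar q}\big(\nabla_p\nabla_{\bar q}a_j-T_{pj}^{m}\nabla_m\bar a_{\bar q}\big).
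\]
Its principal symbol is scalar, equal to that of $\Delta=g^{p\bar q}\partial_p\partial_{\bar q}$. Thus $\cL$ is elliptic of index zero.

\begin{lemma}\label{lem:linearization}
For each $v\in\Omega^1$ there is a real function $\psi$ such that
\[
b\big(\omega+\epsilon(dv)^{1,1}\big)=\epsilon(\cL v+d\psi)+O(\epsilon^2)
\]
uniformly on $X$.
\end{lemma}

\begin{proof}
The metric varies by $\dot g_{j\bar q}=\nabla_{\bar q}a_j+\nabla_j\bar a_{\bar q}$. Put $u=g^{p\bar q}\nabla_{\bar q}a_p$. The first term in \eqref{eq:b} is a trace of the Christoffel symbols of $\nabla$, so its variation is $g^{p\bar q}\nabla_p\dot g_{j\bar q}$. Since $[\nabla_p,\nabla_j]\bar a_{\bar q}=-T^m_{pj}\nabla_m\bar a_{\bar q}$, this equals $(Ea)_j+\partial_j\bar u$. The variation of $\log\det g$ is $u+\bar u$. Hence the variation of $ib^{1,0}$ is $Ea-i\partial\Im u$, and we take $\psi=-\Im u$.
\end{proof}

By Gauduchon's theorem \cite{Gau77}, there is a smooth positive probability measure $\mu$ with $\int_X\Delta u\,d\mu=0$ for all functions $u$. We use $g$ and $\mu$ to define the $L^2$ product on $\Omega^1$, and set $\cK=\ker\cL$.

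\begin{lemma}\label{lem:kernel}
The image of $\cL$ is $\cK^\perp$. For $k\in\cK$, the dual vector field $k^\sharp$ is holomorphic, Killing and $\nabla^-$-parallel, and $Y_k=-\frac12Jk^\sharp$ satisfies
\[
L_{Y_k}\omega=(dk)^{1,1}.
\]
\end{lemma}

\begin{proof}
We compute in a unitary frame. Let $S_{j\bar m}=R_{p\bar pj\bar m}$ be the second Ricci curvature of $\nabla$. For a pluriclosed metric, the $(1,1)$-part of the Bismut Ricci form has components $S_{j\bar m}-T_{pj\bar q}\overline{T_{pm\bar q}}$ \cite{ST1,ST2}, and these vanish in our case. Commuting derivatives,
\[
\Delta|a|^2=2\Re(\bar a_j\nabla_p\nabla_{\bar p}a_j)+|\nabla_pa_j|^2+|\nabla_{\bar m}a_p|^2+S_{j\bar m}\bar a_ja_m .
\]
Substituting the definition of $E$ and completing the square gives
\begin{equation}\label{eq:Bochner}
\Delta|a|^2=2\Re\langle Ea,a\rangle+\sum_{p,j}|\nabla_pa_j|^2+\sum_{p,m}\big|\nabla_{\bar m}a_p+T_{pj\bar m}\bar a_j\big|^2 .
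\end{equation}
If $Ea=0$, the maximum principle shows that $|a|$ is constant and both sums vanish. Polarizing \eqref{eq:Bochner} over $\RR$, we obtain $\Delta\langle v,k\rangle=\langle\cL v,k\rangle$ for $v\in\Omega^1$ and $k\in\cK$. So the image of $\cL$ lies in $\cK^\perp$, and equality holds because the index is zero.

Let $a=ik^{1,0}$ with $k\in\cK$, and $Z^j=g^{j\bar q}\bar a_{\bar q}$. The vanishing of the two sums says that $Z$ is holomorphic and that $\partial_{\bar m}a_p=T_{jp\bar m}Z^j$. Therefore
\[
(L_Zg)_{p\bar m}=T_{jp\bar m}Z^j+\partial_p(g_{j\bar m}Z^j)=\partial_{\bar m}a_p+\partial_p\bar a_{\bar m},
\]
that is, $L_Z\omega=(dk)^{1,1}$. This form is real, while $k^\sharp=i(Z-\bar Z)$ and $Y_k=\Re Z$. Hence $k^\sharp$ is Killing and $L_{Y_k}\omega=(dk)^{1,1}$.

Finally, $i_{Y_k}\omega=\frac12k$, so Cartan's formula gives
\[
i_{Y_k}d\omega=(dk)^{1,1}-\tfrac12dk=\tfrac12dk(J\cdot,J\cdot).
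\]
This reads $dk=-i_{k^\sharp}H$, so $\nabla^-k^\sharp=0$.
\end{proof}

The cokernel of $\cL$ can be removed by an automorphism.

\begin{lemma}\label{lem:gauge}
Let $\omega_1=\omega+(d\xi)^{1,1}$. There are $k\in\cK$ and $v\in\Omega^1$ such that the time-one flow $\varphi$ of $Y_k$ satisfies
\[
\varphi^*\omega_1=\omega-(d\cL v)^{1,1}.
\]
\end{lemma}

\begin{proof}
For $k\in\cK$, let $\varphi_t$ be the flow of $Y_k$. By Lemma \ref{lem:kernel},
\[
\varphi_1^*\omega_1=\omega+(d\xi_k)^{1,1},\qquad\text{where}\quad\xi_k=\varphi_1^*\xi+\int_0^1\varphi_t^*k\,dt .
\]
The holomorphic field $Y_k$ commutes with $k^\sharp=2JY_k$, and $|k|$ is constant. Hence
\[
\langle\xi_k,k\rangle=\xi(k^\sharp)\circ\varphi_1+|k|^2\geq|k|^2-|k|\sup_X|\xi| .
\]
Consider the continuous self-map of the finite-dimensional space $\cK$ which sends $k$ to the orthogonal projection of $\xi_k$. It points outwards on large spheres, so it has a zero by Brouwer's theorem. At a zero we have $\xi_k\in\cK^\perp$, and Lemma \ref{lem:kernel} provides $v$ with $\cL v=-\xi_k$.
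\end{proof}

\section{Holomorphic annuli and variational approach}\label{sec:annuli}

In this section $X$ is compact, and we fix a triple $(\omega_0,\omega_1,\xi)$ of two pluriclosed metrics and a real one-form with $\omega_1-\omega_0=(d\xi)^{1,1}$. We do not assume that the metrics are BHE.

\subsection{The action functional}

For $L>0$, let $\Sigma_L=(0,1)\times\RR/L\ZZ$, with complex coordinate $\tau=s+it$. Let $\gamma_\sigma$ be the circle $s=\sigma$, oriented by $t$. An \emph{annulus of length $L$} is a holomorphic map $f\colon\Sigma_L\to X$ of finite area.

\begin{definition}
The \emph{action} of an annulus is
\begin{equation}\label{eq:action}
\cA(f)=\int_{s<\sigma}f^*\omega_0+\int_{\gamma_\sigma}f^*\xi+\int_{s>\sigma}f^*\omega_1,\qquad 0<\sigma<1 .
\end{equation}
\end{definition}

Since $f^*d\xi=f^*(\omega_1-\omega_0)$, Stokes' theorem shows that the action does not depend on $\sigma$. For the same reason, $\gamma_\sigma$ may be replaced by any smooth simple closed curve separating the two ends. If $f$ is Lipschitz up to the boundary, we may also take $\sigma=0$.

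Put $g_s=(1-s)g_0+sg_1$ and $C_0=\frac12\sup_{s}\sup_X|\xi|^2_{g_s}$. Averaging over $\sigma$ gives
\begin{equation}\label{eq:coercive}
\cA(f)=\int_{\Sigma_L}\big(|f_t|^2_{g_s}+\xi(f_t)\big)\,ds\,dt\geq\frac12\int_{\Sigma_L}|f_t|^2_{g_s}\,ds\,dt-C_0L .
\end{equation}
For $\delta>0$ we set
\[
m_\delta=\inf\big\{\cA(f)+\delta L^2\;:\;L>0,\ f\text{ an annulus of length }L\big\}.
\]

We will use two standard facts about holomorphic maps to a compact hermitian manifold (see \cite[Lem.~4.3.1]{MS} and \cite{Hum}). First, there is $\epsilon_0>0$ such that a map from the disc of radius $r$ with area $A<\epsilon_0$ satisfies
\begin{equation}\label{eq:meanvalue}
|f_t(0)|^2\leq 8A/\pi r^2 .
\end{equation}
Second, a map of finite area extends across an isolated puncture. It follows that a sequence with locally bounded area has a subsequence which converges smoothly, away from a discrete set, to a holomorphic map defined on the whole domain.

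\begin{proposition}\label{prop:minimizer}
If $m_\delta<0$, then $m_\delta$ is attained by an annulus $f$, of length $L\leq C_0/\delta$, which is Lipschitz up to the boundary. For $j=0,1$, the curve $f|_{\gamma_j}$ satisfies $|f_t|^2_{g_j}\leq C_1C_0$ almost everywhere, where $C_1$ is an absolute constant.
\end{proposition}

\begin{proof}
By \eqref{eq:coercive}, along a minimizing sequence the lengths stay in a compact subset of $(0,\infty)$ and the areas are bounded. Lift the maps to the strip $(0,1)\times\RR$ and pass to a subsequence. The lengths converge to some $L$, and the maps converge, away from a discrete set, to an annulus $f$ of length $L$. The first integrand in \eqref{eq:coercive} is at least $-C_0$, so $f$ is a minimizer by Fatou's lemma. Moreover, $-C_0L+\delta L^2\leq m_\delta<0$.

To estimate $f$, we compare it with its restrictions. Let $p\in\gamma_0$, and let $U_r$ be the closed half-disc of small radius $r$ centred at $p$. The domain $\Sigma_L\setminus U_r$ is biholomorphic to some $\Sigma_{L'}$, preserving the order of the ends. Its length $L'$ is the least Dirichlet energy of a function equal to $0$ on one boundary component and to $1$ on the other.

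Take the test function $s\,\phi(|\tau-p|/r)$, where $\phi$ vanishes on $[0,1]$, equals $1$ on $[2,\infty)$ and is affine in between. It agrees with $s$ outside $U_{2r}$, and its gradient has norm at most $3$ on $U_{2r}$. Thus $L'\leq L+60r^2$.

By \eqref{eq:action}, the action of the restriction of $f$ is $\cA(f)-\int_{U_r}f^*\omega_0$. Minimality now gives, for all sufficiently small $r$ and all $p$,
\[
\int_{U_r}f^*\omega_0\leq\delta\big((L+60r^2)^2-L^2\big)\leq180\,\delta Lr^2\leq180\,C_0r^2 .
\]
A point at small distance $r$ from $\gamma_0$ is the centre of a disc of radius $r$ contained in some $U_{2r}$. By \eqref{eq:meanvalue}, we get $|f_t|^2_{g_0}\leq C_1C_0$ on a collar of $\gamma_0$. The same argument applies to $\gamma_1$, with $\omega_1$ in place of $\omega_0$.
\end{proof}

\subsection{Second variation}

Let $f$ be a Lipschitz annulus. For a section $w$ of $f^*T^{1,0}X$ of Sobolev class $H^1$ along $\gamma_j$, set
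\[
B_j(w)=\int_{\gamma_j}g_j\big(-i\nabla^{+}_tw,\bar w\big)\,dt,\qquad j=0,1,
\]
where $\nabla^+$ is the Bismut connection of $\omega_j$. This is a real quadratic form, continuous on $H^1$.

We vary $f$ using a theorem of Forstneri\v c \cite[Thm.~1.2]{For}. Over a relatively compact strongly pseudoconvex domain in a Stein manifold, the graph of a holomorphic map which is continuous up to the boundary has a neighbourhood biholomorphic, preserving fibres, to an open subset of a holomorphic vector bundle. On an annulus this bundle is trivial. Hence
\[
f(\tau)=\Phi(\tau,z(\tau)),
\]
where $z\colon\overline\Sigma_L\to\CC^n$ is Lipschitz and holomorphic in the interior, and $\Phi$ is holomorphic near the graph of $z$ and locally biholomorphic in its second variable.

The differential $d_z\Phi$ trivializes $f^*T^{1,0}X$ over $\overline\Sigma_L$. Given a Laurent polynomial $W$ in $e^{2\pi\tau/L}$ with values in $\CC^n$, and small $\zeta\in\CC$, put
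\[
F_\zeta(\tau)=\Phi\big(\tau,z(\tau)+\zeta W(\tau)\big),\qquad w=\partial_\zeta F_\zeta|_{\zeta=0}=d_z\Phi(W).
\]

\begin{lemma}\label{lem:hessian}
The function $\cA(F_\zeta)$ is smooth, and at $\zeta=0$
\[
\partial_\zeta\partial_{\bar\zeta}\,\cA(F_\zeta)=B_1(w)-B_0(w).
\]
\end{lemma}

\begin{proof}
Let $\chi(s)$ be a smooth function equal to $0$ for $s\leq\frac13$ and to $1$ for $s\geq\frac23$. On the complex surface with coordinates $(\tau,\zeta)$, consider
\begin{align*}
\Theta&=F^*\omega_0+\big(d(\chi F^*\xi)\big)^{1,1}\\
&=i\big(p\,d\tau\wedge d\bar\tau+q\,d\tau\wedge d\bar\zeta+\bar q\,d\zeta\wedge d\bar\tau+r\,d\zeta\wedge d\bar\zeta\big).
\end{align*}
This form equals $F^*\omega_j$ near $\gamma_j$, and $\cA(F_\zeta)=2\int p\,ds\,dt$ by Stokes' theorem. All $\zeta$-derivatives of $p$ are bounded, which gives smoothness.

Since $\partial\dbar\Theta=0$, we have $p_{\zeta\bar\zeta}=q_{\zeta\bar\tau}+\bar q_{\tau\bar\zeta}-r_{\tau\bar\tau}$. Therefore
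\[
2\int_{\rho<s<1-\rho}p_{\zeta\bar\zeta}\,ds\,dt=\Big(\int_{\gamma_{1-\rho}}-\int_{\gamma_\rho}\Big)\Re(2q_\zeta-r_\tau)\,dt .
\]
Near either boundary circle, $q=g_{j\bar l}F^j_\tau\overline{F^l_\zeta}$ and $r=g_{j\bar l}F^j_\zeta\overline{F^l_\zeta}$ for the corresponding metric. So at $\zeta=0$,
\[
2q_\zeta-r_\tau=g_{j\bar l}w^j_\tau\bar w^l+(2\partial_mg_{j\bar l}-\partial_jg_{m\bar l})f^j_\tau w^m\bar w^l .
\]
Now $f^j_t=if^j_\tau$ and $w^j_t=iw^j_\tau$. Conjugating the term with $d\bar z^j$ in \eqref{eq:Bismut}, we see that this expression has the same real part as $g(-i\nabla^+_tw,\bar w)$. The imaginary part of the latter is a $t$-derivative.

It remains to let $\rho\to0$. The integrands are affine in $\partial_tz$ and its conjugate, with coefficients which converge uniformly. The derivatives $\partial_tz$ are bounded and converge weakly to the derivatives of the boundary values, so the formula follows.
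\end{proof}

As a first consequence, the action distinguishes the two metrics.

\begin{lemma}\label{lem:negative}
If $\omega_0\neq\omega_1$, there is a Lipschitz annulus with negative action.
\end{lemma}

\begin{proof}
Choose a point $x$ and $u\in T_x^{1,0}X$ with $g_0(u,\bar u)\neq g_1(u,\bar u)$. In a chart, take $F_\zeta(\tau)=x+\zeta e^{\lambda\tau}u$ with $\lambda=\pm2\pi/L$. Then $\cA(F_0)=0$, and Lemma \ref{lem:hessian} gives
\[
\partial_\zeta\partial_{\bar\zeta}\cA(F_\zeta)|_{\zeta=0}=\lambda L\big(e^{2\lambda}g_1(u,\bar u)-g_0(u,\bar u)\big).
\]
This is negative for large $L$ and one choice of sign. In that case $\zeta=0$ is not a local minimum.
\end{proof}

The next result is the key to our argument. Note that the bound does not depend on the metrics or on the length.

\begin{proposition}\label{prop:holonomy}
Let $D$ be a flat connection on $K_X^{-1}$, and let $f$ be a minimizer as in Proposition \ref{prop:minimizer}. Then
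\[
\int_{\gamma_1}f^*b(\omega_1)-\int_{\gamma_0}f^*b(\omega_0)\geq-2\pi n .
\]
\end{proposition}

\begin{proof}
Identify sections of $f^*T^{1,0}X$ with $\CC^n$-valued functions by means of $d_z\Phi$. Let $\mathcal H$ be the space of holomorphic sections with $H^1$ boundary values. Laurent polynomials are dense in $\mathcal H$, so minimality and Lemma \ref{lem:hessian} give
\begin{equation}\label{eq:stable}
B_1(w)\geq B_0(w)\qquad\text{for all }w\in\mathcal H .
\end{equation}

Diagonalize the Bismut holonomy of $\omega_j$ along $f|_{\gamma_j}$. This yields a periodic Lipschitz unitary frame $e_j=(e_{j,1},\dots,e_{j,n})$ with
\begin{equation}\label{eq:frame}
-i\nabla^+_te_{j,\alpha}=\frac{2\pi\vartheta_{j,\alpha}}{L}\,e_{j,\alpha},\qquad0\leq\vartheta_{j,\alpha}<1 .
\end{equation}
If $w|_{\gamma_j}=\sum c_{\alpha m}e^{2\pi imt/L}e_{j,\alpha}$, then
\begin{equation}\label{eq:modes}
B_j(w)=2\pi\sum_{\alpha,m}(m+\vartheta_{j,\alpha})|c_{\alpha m}|^2 .
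\end{equation}
Regard $e_j$ as a loop of invertible matrices, and let $\nu_j$ be the winding number of $\det e_j$. We claim that $\nu_1\leq\nu_0$.

Let $\Pi_+$ and $\Pi_-$ be the projections of $H^1(\RR/L\ZZ,\CC^n)$ onto the Fourier modes $m\geq0$ and $m<0$. For a Lipschitz loop $e$ of invertible matrices, the Toeplitz operator $\Pi_\pm e\,\Pi_\pm$ on $\Pi_\pm H^1$ is Fredholm, and its index is $\mp$ the winding number of $\det e$ \cite{GK}. (The commutator $[\Pi_\pm,e]$ is compact on $H^1$, because $e$ is an $H^1$-limit of trigonometric polynomials.) Consider
\[
\mathcal T\colon\mathcal H\to\Pi_+H^1\oplus\Pi_-H^1,\qquad\mathcal Tw=\big(\Pi_+(e_1^{-1}w|_{\gamma_1}),\ \Pi_-(e_0^{-1}w|_{\gamma_0})\big).
\]
Write $w=w_++w_-$ for the non-negative and negative parts of the Laurent series. The map $w\mapsto(w_+|_{\gamma_1},w_-|_{\gamma_0})$ identifies $\mathcal H$ with $\Pi_+H^1\oplus\Pi_-H^1$, while $w_+|_{\gamma_0}$ and $w_-|_{\gamma_1}$ depend compactly on $w$. So $\mathcal T$ is a compact perturbation of $\Pi_+e_1^{-1}\Pi_+\oplus\Pi_-e_0^{-1}\Pi_-$, and it has index $\nu_1-\nu_0$.

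If this index were positive, there would be $w\neq0$ with $\mathcal Tw=0$. By \eqref{eq:modes} we would have $B_1(w)<0\leq B_0(w)$, contradicting \eqref{eq:stable}. This proves the claim.

Let $\eta$ be the nowhere vanishing section of $f^*K_X^{-1}$ given by the trivialization, so that $e_{j,1}\wedge\dots\wedge e_{j,n}=(\det e_j)\eta$. The trace of \eqref{eq:frame} gives
\[
2\pi\sum_\alpha\vartheta_{j,\alpha}=2\pi\nu_j+\int_{\gamma_j}f^*b(\omega_j)+\Im\int_{\gamma_j}\frac{D\eta}{\eta}.
\]
Since $D$ is flat, the last term is the same for $j=0$ and $j=1$. We subtract the two identities and use $\nu_1\leq\nu_0$ and $0\leq\vartheta_{j,\alpha}<1$.
\end{proof}

\section{The twisted Calabi-Yau equation}

\subsection{Uniqueness}

We first show that the Aeppli class of a BHE metric determines its holonomy on the canonical bundle.

\begin{lemma}\label{lem:exact}
Let $\omega_0,\omega_1$ be BHE metrics in the same Aeppli class on a compact manifold $X$, and let $D$ be induced by the Bismut connection of $\omega_0$. Then $b(\omega_1)$ is exact.
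\end{lemma}

\begin{proof}
The form $\beta=b(\omega_1)$ is closed. If it is not exact, its integral along some real-analytic loop is less than $-2\pi n$. After rescaling its parameter, this loop extends to an annulus $f_*$, of some length $L_*$. For any annulus $f$, write $\beta[f]=\int_{\gamma_\sigma}f^*\beta$, which does not depend on $\sigma$.

Let $\cA$ and $C_0$ correspond to a triple $(\omega_0,\omega_1,\xi)$. For $R>0$, the triple $(\omega_0,\omega_1,\xi+R\beta)$ has action $\cA(f)+R\beta[f]$. Its infimum for $\delta=1$ satisfies
\[
m_1\leq\cA(f_*)+L_*^2+R\beta[f_*],
\]
which is negative for large $R$. By Proposition \ref{prop:holonomy}, a minimizer $f$ has $\beta[f]\geq-2\pi n$. Together with \eqref{eq:coercive} this gives $m_1\geq-C_0^2/4-2\pi nR$. Since $\beta[f_*]<-2\pi n$, the two bounds are incompatible as $R\to\infty$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\omega_0,\omega_1$ be BHE metrics on a compact complex manifold $X$, with $[\omega_0]=[\omega_1]\in H^{1,1}_A(X,\RR)$. Then $\omega_0=\varphi^*\omega_1$ for some $\varphi\in\Aut_0X$. More precisely, $\varphi$ can be taken to be the time-one flow of $JW$, where $W$ is a holomorphic Killing field of $\omega_0$ which is $\nabla^-$-parallel.
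\end{theorem}

\begin{proof}
Let $D$ and $\cL$ be associated to $\omega_0$. By Lemmas \ref{lem:kernel} and \ref{lem:gauge}, after replacing $\omega_1$ by $\varphi^*\omega_1$ with $\varphi$ of the stated form, we have
\[
\omega_1-\omega_0=(d\xi)^{1,1},\qquad\xi=-\cL v,
\]
for some $v\in\Omega^1$. We suppose that $\omega_0\neq\omega_1$ and derive a contradiction.

For small $\epsilon>0$, the form $\omega^\epsilon=\omega_0+\epsilon(dv)^{1,1}$ is a pluriclosed metric. We apply Section \ref{sec:annuli} to the triple $(\omega^\epsilon,\omega_1,\xi-\epsilon v)$, whose action and infima we denote by $\cA^\epsilon$ and $m^\epsilon_\delta$. Below, $C$ denotes constants independent of $\epsilon$ and $\delta$.

By Lemma \ref{lem:negative} and continuity in $\epsilon$, there are a constant $\kappa>0$ and an annulus $f_*$ of length $L_*$ such that $\cA^\epsilon(f_*)\leq-2\kappa L_*$ for all small $\epsilon$. Its $N$-fold cover has length $NL_*$ and action at most $-2\kappa NL_*$. Choosing $N\geq1$ with $|NL_*-\kappa/\delta|\leq L_*$, we obtain
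\begin{equation}\label{eq:upper}
m_\delta^\epsilon\leq\delta L_*^2-\kappa^2/\delta .
\end{equation}
This is negative for small $\delta$, so Proposition \ref{prop:minimizer} provides a minimizer $f$. The constant $C_0$ is bounded independently of $\epsilon$. Hence the curve $f|_{\gamma_0}$ has Riemannian length at most $C/\delta$.

By Lemma \ref{lem:exact}, $b(\omega_1)$ is exact. By Lemma \ref{lem:linearization}, $b(\omega^\epsilon)=-\epsilon\xi+\epsilon\,d\psi+O(\epsilon^2)$. Proposition \ref{prop:holonomy} therefore gives
\[
\epsilon\int_{\gamma_0}f^*\xi\geq-2\pi n-C\epsilon^2/\delta .
\]
Using \eqref{eq:action} with $\sigma=0$, we deduce
\[
m^\epsilon_\delta\geq\cA^\epsilon(f)=\int_{\Sigma_L}f^*\omega_1+\int_{\gamma_0}f^*(\xi-\epsilon v)\geq-\frac{2\pi n}{\epsilon}-\frac{C\epsilon}{\delta}.
\]
Compare this with \eqref{eq:upper}, multiply by $\delta$ and let $\delta\to0$. The result is $\kappa^2\leq C\epsilon$, which is false for small $\epsilon$.
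\end{proof}

\begin{corollary}\label{cor:tCY}
Let $(\Psi_0,\omega_0)$ and $(\Psi_1,\omega_1)$ be solutions of \eqref{eq:tCY} on a compact complex manifold $X$, with the same Aeppli class. Then $\varphi^*\omega_1=\omega_0$ and $\varphi^*\Psi_1=e^{i\vartheta}\Psi_0$ for some $\varphi\in\Aut_0X$ and $\vartheta\in\RR$.
\end{corollary}

\begin{proof}
Take $\varphi$ from Theorem \ref{th:main}. Both $\varphi^*\Psi_1$ and $\Psi_0$ have unit norm and are parallel for the Bismut connection of $\omega_0$.
\end{proof}

\begin{remark}\label{rem:aut}
The Hopf surface $M=(\CC^2\setminus\{0\})/(z\sim2z)$ carries the solution
\[
\omega_M=i|z|^{-2}(dz_1\wedge d\bar z_1+dz_2\wedge d\bar z_2),\qquad\Psi_M=|z|^{-2}dz_1\wedge dz_2 .
\]
The group $\SL(2,\CC)$ acts trivially on $H^{1,1}_A(M,\RR)\cong\RR$, but only $\SU(2)$ preserves $\omega_M$. So the automorphisms in Corollary \ref{cor:tCY} cannot be omitted, and \cite[Thm.~2.15]{GRST} is to be read in this sense as well.
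\end{remark}

\subsection{Aeppli classes without solutions}

By Theorem \ref{th:main}, a class contains no solution of \eqref{eq:tCY} as soon as it contains a BHE metric which is not part of a solution. Recall that two pluriclosed metrics $\omega,\omega'$ determine the same holomorphic Courant algebroid when $\partial(\omega'-\omega)\in d\Omega^{2,0}$ \cite[Thm.~3.5]{GRST}. The examples below are Bismut-flat manifolds, of the kind studied in \cite{BP}.

\begin{theorem}\label{th:nonexistence}
For every $n\geq3$ there is a compact complex $n$-fold with a solution $(\Psi,\omega_0)$ of \eqref{eq:tCY}, and with positive Aeppli classes arbitrarily close to $[\omega_0]$ which contain no solution. These classes determine the same holomorphic Courant algebroid as $\omega_0$.
\end{theorem}

\begin{proof}
Let $X=M\times(\CC/(\ZZ+i\ZZ))^{n-2}$, with the product solution
\[
\omega_0=\omega_M+i\sum_j dw_j\wedge d\bar w_j,\qquad\Psi=\Psi_M\wedge dw_1\wedge\dots\wedge dw_{n-2}.
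\]
For $a\in\CC$, consider the automorphism $F_a(z,w)=(e^{aw_1}z,w)$ of the universal cover. With $\eta=\partial\log|z|^2$, we have
\[
\omega_a:=F_a^*\omega_0=\omega_0+i\big(a\,dw_1\wedge\bar\eta+\bar a\,\eta\wedge d\bar w_1+|a|^2dw_1\wedge d\bar w_1\big).
\]
This form descends to a BHE metric on $X$, and $\partial(\omega_a-\omega_0)=d(ia\,\eta\wedge dw_1)$.

On the universal cover, the $(n,0)$-forms parallel for the Bismut connection of $\omega_a$ are the constant multiples of $F_a^*\Psi=e^{2i\Im(aw_1)}\Psi$. This form descends to $X$ only if $a\in\pi(\ZZ+i\ZZ)$. For any other $a$, Theorem \ref{th:main} shows that $[\omega_a]$ contains no solution of \eqref{eq:tCY}.
\end{proof}

The obstruction above is the holonomy of a flat connection. The next example shows that existence still fails if $\Psi$ is only required to exist locally.

\begin{example}
On the $j$-th factor of $M\times M$, put $x_j=d\log|z|^2$, $y_j=d^c\log|z|^2$ and $\sigma_j=dy_j$. For $|t|<1$, consider the hermitian form
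\[
\omega_t=\sigma_1+\sigma_2+x_1\wedge y_1+x_2\wedge y_2+t(x_1\wedge x_2+y_1\wedge y_2).
\]
At $t=0$ it is twice the product metric, so it solves \eqref{eq:tCY}. We have
\[
d\omega_t=-\sigma_1\wedge(x_1-ty_2)-\sigma_2\wedge(x_2+ty_1),\qquad\theta_{\omega_t}=-x_1-x_2+t(y_2-y_1).
\]
It follows that $dd^c\omega_t=-\sigma_1^2-\sigma_2^2=0$ and that $dJ\theta_{\omega_t}$ is independent of $t$. Also $\omega_t^4=(1-t^2)\omega_0^4$. The Bismut Ricci form differs from the Chern Ricci form by a fixed multiple of $dJ\theta_\omega$ \cite{Gau97}, so every $\omega_t$ is BHE. But $d\theta_{\omega_t}=t(\sigma_2-\sigma_1)$. Hence, for $t\neq0$, no BHE metric in $[\omega_t]$ has closed Lee form.
\end{example}

\section{The twisted Hull-Strominger system}

We recall the Aeppli classes of \cite[Sec.~3.3]{GRST}. Let $h_t$ be a path of reductions, such that the subbundles $P_{h_t}\subset P$ move with normal velocity $is_t$, where $s_t\in\Omega^0(\operatorname{ad}P_{h_t})$. The Chern connections vary by $\dot A=-2i\partial^As$. The Bott-Chern form
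\[
R(h_1,h_0)=\int_0^12c(s_t,F_{h_t})\,dt
\]
is independent of the path modulo $\operatorname{Im}(\partial\oplus\dbar)$, and $dd^cR(h_1,h_0)=c(F_{h_1}\wedge F_{h_1})-c(F_{h_0}\wedge F_{h_0})$. For hermitian metrics on a vector bundle and $c=\tr$, the integrand is $i\tr(h^{-1}\dot hF_h)$.

By \cite[Lem.~3.24]{GRST}, two solutions of \eqref{eq:tHS} are metrics on the same Courant algebroid with the same Aeppli class exactly when
\begin{equation}\label{eq:sameclass}
\omega_1-\omega_0-R(h_1,h_0)\in\operatorname{Im}(\partial\oplus\dbar).
\end{equation}

\subsection{Positive pairings}

Assume that $c$ is positive definite on $\fk$. We reduce \eqref{eq:tHS} to the BHE equation on the total space of a $K$-bundle. For torus bundles this construction is well known \cite{GGP,ABLS}. Replacing $P$ by $P\times\CC^*$ with the trivial reduction on the second factor if necessary, we assume that $K$ has even dimension.

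Following Samelson \cite{Sam}, let $\fs\subset\fk\otimes\CC$ be the sum of the positive root spaces and a maximal isotropic subspace of the Cartan subalgebra. It is an isotropic subalgebra, and $\fs=\{ix-Ix:x\in\fk\}$ for an orthogonal complex structure $I$ on $\fk$. The three-form $\Xi(x,y,z)=c(x,[y,z])$ vanishes on $\fs$, which means that
\begin{equation}\label{eq:Cartan}
\Xi(x,y,z)=\Xi(x,Iy,Iz)+\Xi(Ix,y,Iz)+\Xi(Ix,Iy,z).
\end{equation}

Let $S=\exp\fs$. By the Iwasawa decomposition, $S$ is a closed complex subgroup and multiplication $K\times S\to G$ is a diffeomorphism. So $\pi\colon Z=P/S\to X$ is a compact complex manifold, and each reduction $h$ identifies $Z$ with $P_h$. Under this identification the complex structure is $J$ on the horizontal spaces of the Chern connection $A$, and $I$ on the vertical spaces. A pair $(\omega,h)$ defines a hermitian form
\[
\widehat\omega=\pi^*\omega+\omega_h,\qquad\omega_h=\tfrac12c(IA\wedge A).
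\]
We denote the fundamental vector field of $x\in\fk$ again by $x$.

\begin{lemma}\label{lem:lift}
If $(\Psi,\omega,h)$ solves \eqref{eq:tHS}, then $\widehat\omega$ is BHE and the fundamental vector fields are $\nabla^+$-parallel. If two solutions satisfy \eqref{eq:sameclass}, then $[\widehat\omega_0]=[\widehat\omega_1]\in H^{1,1}_A(Z,\RR)$.
\end{lemma}

\begin{proof}
Write $F=F_h$. We have $d\omega_h=-c(IA\wedge F)+\frac12c(IA\wedge[A,A])$. Since $F$ has type $(1,1)$, \eqref{eq:Cartan} shows that the torsion of $\widehat\omega$ is
\[
\widehat H=\pi^*H+c(A\wedge F)-\tfrac16c(A\wedge[A,A]).
\]
Hence $d\widehat H=\pi^*(c(F\wedge F)-dd^c\omega)=0$. Each $x\in\fk$ is Killing and satisfies $d\,c(x,A)=i_x\widehat H$, so it is $\nabla^+$-parallel.

For horizontal lifts $U,U'$ of vector fields on $X$, the derivative $\nabla^+_UU'$ is the lift of the Bismut derivative on $X$, and $\widehat g(\nabla^+_xU,U')=c(x,F(U,U'))$. The complex trace of the last expression vanishes because $F\wedge\omega^{n-1}=0$. So the connection on $K_Z^{-1}$ is pulled back from $K_X^{-1}$, where it is flat.

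For the second statement, consider a path $h_t$. The embeddings $Z\cong P_{h_t}\subset P$ move along the $S$-orbits, and hence with velocity $y=is-Is$. The connection form, pulled back to $Z$, varies by $\dot A=-2i\partial^As+dy+[A,y]$. For horizontal $U$ and $x\in\fk$ this reads
\[
\dot A(U)=-d^As(JU)-I\,d^As(U),\qquad\dot A(x)=I[x,s]-[x,Is].
\]
As $\dot\omega_h=c(IA\wedge\dot A)$, we find $\dot\omega_h(U,U')=0$ and, using \eqref{eq:Cartan},
\begin{align*}
\dot\omega_h(x,U)&=-c(x,d^As(U))-c(Ix,d^As(JU)),\\
\dot\omega_h(x,x')&=\Xi(x,x',s)+\Xi(Ix,Ix',s).
\end{align*}
On the other hand, the one-form $\alpha=c(s,A)$ satisfies
\[
d\alpha(U,U')=c(s,F(U,U')),\quad d\alpha(x,U)=-c(x,d^As(U)),\quad d\alpha(x,x')=\Xi(x,x',s).
\]
Therefore $\dot\omega_h+2\pi^*c(s,F)=2(d\alpha)^{1,1}$. Integrating in $t$, we conclude that $\widehat\omega_1-\widehat\omega_0$ equals $\pi^*(\omega_1-\omega_0-R(h_1,h_0))$ modulo $\operatorname{Im}(\partial\oplus\dbar)$.
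\end{proof}

\begin{theorem}\label{th:positive}
If $c$ is positive definite on $\fk$, two solutions of \eqref{eq:tHS} on $(X,P)$ with the same Aeppli class are related by a holomorphic automorphism of $P$ covering an element of $\Aut_0X$, up to a constant phase in $\Psi$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:lift} and Theorem \ref{th:main}, the time-one flow of $JW$ pulls $\widehat\omega_1$ back to $\widehat\omega_0$. Here $W$ is a holomorphic Killing field on $Z\cong P_{h_0}$ with $\nabla^-W=0$. A $\nabla^-$-parallel field commutes with a $\nabla^+$-parallel one, because
\[
\widehat g([W,x],\cdot)=-\tfrac12\widehat H(W,x,\cdot)-\tfrac12\widehat H(x,W,\cdot)=0 .
\]
So $W$ is $K$-invariant. Being Killing and holomorphic, it preserves $A$ and projects to a holomorphic field on $X$. It therefore extends to a $G$-invariant holomorphic field $\widetilde W$ on $P$.

The time-one flow of $J\widetilde W$ is an automorphism $\Phi$ of $P$, which covers some $\varphi\in\Aut_0X$ and induces the flow of $JW$ on $Z$. Thus $(\varphi^*\omega_1,\Phi^*h_1)$ and $(\omega_0,h_0)$ define the same metric on $Z$. Since $\pi$ is a Riemannian submersion, $\varphi^*\omega_1=\omega_0$.

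Now $\Phi^*h_1$ and $h_0$ are Hermite-Einstein reductions for the same metric, so they differ by a holomorphic gauge transformation \cite{LT}. The forms $\Psi$ are compared as in Corollary \ref{cor:tCY}. If a factor $\CC^*$ was added, we pass to the quotient by it.
\end{proof}

\subsection{Indefinite pairings}

Our counterexample comes from the degeneration of Hermite-Einstein metrics at a wall in the K\"ahler cone (cf.~\cite{CT}). Near the wall the curvature stays bounded, but the Bott-Chern form diverges logarithmically.

\begin{theorem}\label{th:indefinite}
For every $n\geq2$ there are a compact K\"ahler $n$-fold $X$ with trivial canonical bundle, an $\SL(2,\CC)\times\SL(2,\CC)$-bundle $P$ and an indefinite pairing $c$, with two solutions of the Hull-Strominger system which have the same Aeppli class and whose hermitian forms are not related by any automorphism of $X$.
\end{theorem}

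\begin{proof}
We start with $n=2$. Let $X$ be a K3 surface whose Picard group is generated by a line bundle $N$, where $l=c_1(N)$ has $l^2=-24$. Such a surface exists by surjectivity of the period map \cite{Huy}. It has no $(-2)$-curves, so there is a K\"ahler class $\kappa_0$ with $\kappa_0\cdot l=0$. Put $\kappa_r=\kappa_0+rl$. For a K\"ahler class $\kappa$, let $\omega_\kappa$ be its Ricci-flat metric, which depends smoothly on $\kappa$.

Since $\chi(N^2)=-46$, there is a non-zero class $[\beta]\in H^1(X,N^2)$. Let $V_\epsilon$ be $N\oplus N^{-1}$ with the holomorphic structure $\dbar+\epsilon\beta$, and let $V=V_1$. For $\epsilon>0$, the map $\diag(\epsilon^{1/2},\epsilon^{-1/2})$ is an isomorphism $V\to V_\epsilon$. We take $P$ to be the bundle of unimodular frames of $V$ and $TX$, with
\[
c=\tr_V-\tr_{TX}.
\]
As $c_2(V)=24=c_2(TX)$, the form $c(F_h\wedge F_h)$ has integral zero.

Suppose that $V$ has a Hermite-Einstein metric for $\omega_\kappa$. Together with the Ricci-flat metric on $TX$, normalized to have unit determinant, it gives a reduction $h$. Let $u$ be the function of mean zero with $dd^c(u\omega_\kappa)=c(F_h\wedge F_h)$. For $t>\sup|u|$, the pair $((t+u)\omega_\kappa,h)$ solves the Hull-Strominger system.

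Fix a reduction $h_0$ and a real $(1,1)$-form $\tau_0$ with $dd^c\tau_0=c(F_{h_0}\wedge F_{h_0})$. By \eqref{eq:sameclass}, the Aeppli class of this solution is measured by
\[
t\kappa+e(\kappa)\in H^{1,1}(X,\RR),\qquad\text{where}\quad e(\kappa)=[u\omega_\kappa-\tau_0-R(h,h_0)].
\]
We will show that this quantity takes some value twice.

Let $k$ be the diagonal Hermite-Einstein metric of unit determinant on $V_0$, for $\omega_{\kappa_0}$. Its parallel traceless hermitian endomorphisms are the multiples of $\rho=\diag(1,-1)$. Consider the Hermite-Einstein equation on $V_\epsilon$, for the form $\omega_{\kappa_r}$ and the metric $ke^s$, where $s$ is traceless, hermitian and $L^2$-orthogonal to $\rho$.

At $(\epsilon,r,s)=0$, the derivative in $s$ is a Laplacian, which maps $\rho^\perp$ isomorphically to itself. The derivative in $r$ has $\rho$-component a non-zero multiple of $l^2$. The implicit function theorem gives solutions $(r(\epsilon),s(\epsilon))$, smooth in $\epsilon$ and vanishing at $\epsilon=0$.

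For $\epsilon>0$ the extension does not split, so its subbundle $N$ has negative degree. That is, $r(\epsilon)>0$. Fix one such value $r_*$, and set $\kappa_*=\kappa_{r_*}$. The only line bundle of $\kappa_*$-degree zero is the trivial one, and $c_2(V)\neq0$. Hence the polystable bundle $V$ is $\kappa_*$-stable. By the implicit function theorem again, $V$ has Hermite-Einstein metrics depending continuously on $\kappa$ in a closed ball $B$ centred at $\kappa_*$, which we take disjoint from $l^\perp$. On $B$, the class $e(\kappa)$ is continuous and the functions $u$ are uniformly bounded.

Next we estimate $e(\kappa_{r(\epsilon)})$ as $\epsilon\to0$, using the metric $ke^{s(\epsilon)}$ on $V_\epsilon\cong V$. Its curvature converges, so $u$ is bounded. The contributions to $R$ of $TX$ and of the factor $e^{s(\epsilon)}$ are bounded as well.

On $V$, the metric $k$ of $V_\lambda$ becomes $k_\lambda=k\diag(\lambda,\lambda^{-1})$. Its curvature $F_\lambda$ satisfies $i\tr(\rho F_\lambda)=2iF_N+O(\lambda)$. Hence
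\[
R(k_\epsilon,k_1)=-\int_\epsilon^1i\tr(\rho F_\lambda)\frac{d\lambda}{\lambda}=-2iF_N\log(1/\epsilon)+O(1).
\]
Pairing with closed $(1,1)$-forms, we obtain $e(\kappa_{r(\epsilon)})=4\pi\log(1/\epsilon)\,l+O(1)$.

Now take $t=4\pi r_*^{-1}\log(1/\epsilon)$, which tends to infinity. Then
\[
t\kappa_{r(\epsilon)}+e(\kappa_{r(\epsilon)})=t\kappa^\epsilon,\qquad\text{with}\quad\kappa^\epsilon\to\kappa_* .
\]
For small $\epsilon$, the map $\kappa\mapsto\kappa^\epsilon-e(\kappa)/t$ sends $B$ into itself, so it has a fixed point $\kappa'$. The solutions given by $(\kappa_{r(\epsilon)},t)$ and $(\kappa',t)$ have the same Aeppli class.

The conformal class of a solution determines $\kappa$ up to scale, and automorphisms of $X$ preserve $\pm l$. So $|\kappa\cdot l|/\sqrt{\kappa^2}$ is an invariant of the solution. It tends to zero for $\kappa_{r(\epsilon)}$ and is bounded away from zero on $B$. Thus the two solutions are not related by an automorphism.

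For $n>2$, take the product with a flat complex torus. Every automorphism of the product permutes the K3 fibres, so the same invariant applies.
\end{proof}

\begin{remark}\label{rem:sign}
In physics one takes $c=\alpha(\tr_{TX}-\tr_V)$ with $\alpha>0$. Theorem \ref{th:indefinite} has this form with $\alpha<0$. Since $V$ and $TX$ are isomorphic as smooth bundles, it can also be read as an example with $\alpha>0$ in which the tangent bundle carries a non-standard holomorphic structure. We do not know whether uniqueness holds for $\alpha>0$ and the standard holomorphic structure on $TX$.
\end{remark}

\end{document}
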